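\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\mm}{minmod}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Optimal error estimate for the minmod Finite Volume scheme applied to scalar conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Summary.} We consider the second-order Finite Volume scheme with the minmod limiter, in its upwind and Nessyahu--Tadmor forms, for a one-dimensional conservation law with a linear or uniformly convex flux. Under a CFL condition, we prove that for $BV$ data the error in $L^\infty(0,t;L^1)$ is of order $h^{2/3}$, against $h^{1/2}$ for first-order schemes. The exponent $2/3$ is optimal for both kinds of fluxes.

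\section{Introduction}\label{s1}

For data of bounded variation, monotone Finite Volume schemes on a mesh of size $h$ converge in $L^\infty(0,t;L^1)$ at the speed $h^{1/2}$. This is due to Kuznetsov \cite{Kuz} on cartesian grids, and to Merlet and Vovelle \cite{MV} for linear advection on unstructured meshes. The exponent cannot be improved \cite{TT,Sab}. To converge faster, one uses in practice second-order schemes with slope limiters \cite{vL,Har,Swe,NT90}, the most basic limiter being minmod. This paper determines the speed of convergence of the minmod scheme in one space dimension. Two features of the problem should be kept in mind.
\medskip

{\it 1.} As stressed in \cite{MV}, the speed of convergence for $BV$ data is not given by the formal order of a scheme. For second-order schemes, modified equations and computations predict the speed $h^{2/3}$ at a contact discontinuity \cite{BAR}.
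\medskip

{\it 2.} The minmod scheme is nonlinear even when the equation is linear. It diminishes the total variation, but it is not monotone. The cell entropy inequalities used by Kuznetsov and the superposition principle used by Merlet and Vovelle are both unavailable.
\medskip

For these reasons, the known estimates for limited schemes are mostly no better than those for first-order schemes; see \cite{CH} for nonlinear equations on unstructured meshes, and the discussion in \cite{KR}. For convex fluxes, convergence is proved in \cite{LS,PTb}, and the theory of Nessyahu, Tadmor and Tassa \cite{NT92,NTT} gives the order $1/2$ in $L^1$ for schemes which satisfy a one-sided Lipschitz bound.

The works closest to ours are those of Konyagin, Popov and Trifonov. For linear advection they prove that the minmod scheme diminishes the $\ell^2$-norm of the increments $u_j-u_{j-1}$ and converges with order $1/2$ \cite{KPT}. For monotone data, the order $5/8$ in $L^2$ is obtained in \cite{PTa}. For convex fluxes and a small CFL number, \cite{PTb} shows that the Nessyahu--Tadmor scheme diminishes the $\ell^2$-norm of the positive increments, and deduces convergence, with an error estimate for monotone data. To our knowledge, no order higher than $1/2$ was known for the minmod scheme with general $BV$ data, or with discontinuous solutions of a nonlinear equation.

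We prove the order $2/3$ in Theorem~\ref{main} and its optimality in Theorem~\ref{opt}. Besides the $\ell^2$-stability just quoted, we borrow three ideas. Measuring the error on the primitive and interpolating with the total variation comes from \cite{NT92,LT}. The decomposition in level sets comes from \cite{MV}, where it is applied to the initial data; here it is applied to the increments, at each time step. The comparison of the loss of energy with the $L^1$-error, which we use for a lower bound, is also taken from \cite{MV}.

The rest of this introduction presents the equation, the scheme, the results and the outline of the proof. Section~\ref{s2} collects elementary properties of the scheme. In Section~\ref{s3} we write the equation satisfied by the primitive of the approximate solution. Section~\ref{s4} contains the Energy estimates. The two parts of Theorem~\ref{main} are proved in Sections~\ref{s5} and~\ref{s6}, and Theorem~\ref{opt} in Section~\ref{s7}.

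\subsection*{Notations}
We write $a^\pm=\max(\pm a,0)$, and $\mm(a,b)$ is the median of $0$, $a$, $b$. The space $BV(\R)$ consists of the functions with finite total variation $\|\cdot\|_{TV}$; they need not be integrable. For a sequence $(y_j)_{j\in\Z}$ we set
$$
\Delta y_j=y_j-y_{j-1},\qquad y^\flat_j=\min(y_j,y_{j+1}),
$$
$$
\hat y_j=\max_{|i-j|\le3}|y_i|,\qquad \osc_j y=\max_{|i-j|\le 3}y_i-\min_{|i-j|\le3}y_i .
$$
Functions act on sequences term by term.

\subsection{The conservation law}

We consider
\begin{equation}\label{PB}
u_t+f(u)_x=0\quad (x\in\R,\ t>0),\qquad u(\cdot,0)=u_0\in BV(\R).
\end{equation}
The values of $u_0$ lie in a compact interval $I$, and $f\in C^2(I)$. We treat two cases:
$$
\mbox{(L)}\quad f\mbox{ is affine};\qquad\qquad \mbox{(C)}\quad f''>0\mbox{ on }I.
$$
We extend $f$ to $\R$ with the same bounds on $f''$. The following facts are classical (see \cite{Kru} and \cite[\S3.3--3.4]{Eva}).

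\begin{theorem}\label{exact}
The entropy solution $u(\cdot,t)=\mathcal S_tu_0$ of \eqref{PB} takes its values in $I$. The semigroup $\mathcal S_t$ is a contraction for the $L^1$-distance, does not increase the total variation, and $\|\mathcal S_tu_0-u_0\|_{L^1}\le t\max_I|f'|\,\|u_0\|_{TV}$.

If $U'=u_0$, then $\mathcal S_tu_0=(S_tU)'$, where the semigroup $S_t$ is given in case {\rm(L)} by $S_tU(x)=U(x-f't)-tf(0)$, and in case {\rm(C)} by
\begin{equation}\label{HL}
S_tU(x)=\min_{y\in\R}\Big\{U(y)+tf^*\Big(\frac{x-y}{t}\Big)\Big\}.
\end{equation}
Here $f^*$ is the Legendre transform of $f$. The smallest minimizer in \eqref{HL} is a nondecreasing function of $x$.
\end{theorem}

\subsection{Finite Volume scheme}

The cells have length $h$ and centers $jh$, the time step is $\delta t$, and $u^0_j$ is the mean of $u_0$ on the $j$-th cell. We set
$$
\lambda=\delta t/h,\qquad \phi=\lambda f,\qquad m=\min_I\phi'',\qquad M=\max_I\phi'',\qquad B(\nu)=\tfrac12\nu(1-\nu).
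$$
The increments, the limited slopes and the local Courant numbers are
$$
v_j=\Delta u_j,\qquad s_j=\mm(v_j,v_{j+1}),\qquad \nu_j=\int_0^1\phi'(u_{j-1}+rv_j)\,dr .
$$
The scheme reads
\begin{equation}\label{scheme}
u^{n+1}_j=u^n_j-F^n_j+F^n_{j-1},\qquad F_j=\phi(u_j)+\beta_js_j,
\end{equation}
where $\beta_j$ is a function of $(u_{j-1},u_j,u_{j+1})\in I^3$. We assume that, for some $\theta\in(0,1/2]$,
\begin{gather}
\theta\le\phi'\le1-\theta\quad\mbox{on }I,\label{CFL}\\
0\le\beta_j\le\min(1-\nu_j,\nu_{j+1}),\qquad |\beta_j-B(\nu_j)|\le M(|v_j|+|v_{j+1}|).\label{beta}
\end{gather}
The first condition in \eqref{beta} makes the scheme diminish the total variation, and the second one expresses its formal second order. The approximate solution $u_h(\cdot,n\delta t)$ is equal to $u^n_j$ on the $j$-th cell.

In case (L), $\nu=\phi'$ is a constant and necessarily $\beta_j=B(\nu)$. This is the usual minmod scheme, and every $\nu\in(0,1)$ is allowed. In case (C), the framework contains the following schemes.
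\smallskip

{\it (a) The flux-limited Lax--Wendroff scheme,} $\beta_j=B(\nu_{j+1})$. The conditions hold if $0<\phi'\le7/8$.
\smallskip

{\it (b) The MUSCL--Hancock scheme,} $F_j=\phi\big(u_j+\frac12(1-\phi'(u_j))s_j\big)$. Here $\beta_j$ is $\frac12(1-\phi'(u_j))$ times a mean of $\phi'$ between $u_j$ and $u_j+s_j/2$. The conditions hold if $0<\max_I\phi'\le\min(2/3,2\min_I\phi')$.
\smallskip

{\it (c) The Nessyahu--Tadmor scheme} \cite{NT90}, for which $f'$ may change sign:
$$
u^{n+1}_{j-1/2}=\tfrac12(u_{j-1}+u_j)+\tfrac18(s_{j-1}-s_j)-\lambda\big(f(u_j^*)-f(u^*_{j-1})\big),
$$
with $u_j^*=u_j-\frac\lambda2f'(u_j)s_j$. In the frame which moves with the staggered grid, $f(u)$ is replaced by $f(u)+u/(2\lambda)$ and the scheme takes the form \eqref{scheme}. In terms of the original flux, $\beta_j=\frac18-\frac12\lambda^2f'(u_j)\bar f'_j$, where $\bar f'_j$ is the mean of $f'$ between $u_j$ and $u_j^*$. If $\lambda\max_I|f'|\le0.3$, then $0.08\le\beta_j\le0.17$ and the conditions hold with $\theta=1/5$.

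\subsection*{Main results}

The letters $C$, $c$ denote positive constants which depend only on $\theta$ and, in case (C), on the ratio $M/m=\max_If''/\min_If''$.

\begin{theorem}\label{main}
Let $u_0\in BV(\R)$ and $t=N\delta t$, $N\ge1$. Assume \eqref{CFL}--\eqref{beta}. In case {\rm(L)},
\begin{equation}\label{estL}
\|u_h(\cdot,t)-u(\cdot,t)\|_{L^1}\le C\,\|u_0\|_{TV}\,(t/\lambda)^{1/3}h^{2/3}.
\end{equation}
In case {\rm(C)}, there is $\kappa>0$, depending only on $\theta$ and $M/m$, with the following property. If
\begin{equation}\label{small}
M\min\Big(\sup u_0-\inf u_0,\ \|(v^0)^+\|_{\ell^{4/3}}\Big)\le\kappa
\end{equation}
and if $u_0$ is constant on each side of an interval of length $\ell$, then
\begin{equation}\label{estC}
\|u_h(\cdot,t)-u(\cdot,t)\|_{L^1}\le C\,\Xi\,\|u_0\|_{TV}\,(t/\lambda)^{1/3}h^{2/3},
\end{equation}
where the factor
$$
\Xi=\Big(1+\log^+\frac{\ell+t/\lambda}{t\,\|u_0\|_{TV}\min_If''}\Big)^{1/2}
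$$
does not depend on $h$.
\end{theorem}

\begin{remark}[On condition \eqref{small}]
For the Nessyahu--Tadmor scheme, $\theta$ and $M/m$ do not depend on $\lambda$, while $M=\lambda\max_If''$. So \eqref{small} is a CFL condition, of the same nature as in \cite{PTb}, and under it all $BV$ data are covered. For each of the schemes (a)--(c), \eqref{small} also holds for small $h$, with no further restriction on $\lambda$, if $u_0$ has no upward jump. Indeed $\max_j(v^0_j)^+$ then tends to $0$, while $\sum_j|v_j^0|\le\|u_0\|_{TV}$.
\end{remark}

\begin{remark}
Both the equation and the scheme have a finite speed of propagation. Without the assumption that $u_0$ is constant at infinity, \eqref{estC} therefore gives the order $h^{2/3}$ on every bounded interval.
\end{remark}

\begin{theorem}\label{opt}
Fix $t>0$ and $\lambda>0$, assume \eqref{CFL}--\eqref{beta} with $I$ of positive length, and let $h=t/(\lambda N)$. There is $c_*>0$ such that, for all large $N$,
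$$
\max_{n\le N}\|u_h(\cdot,n\delta t)-u(\cdot,n\delta t)\|_{L^1}\ge c_*h^{2/3}
$$
for the following data. In case {\rm(L)}, $u_0=\mathbf 1_{(0,1)}$. In case {\rm(C)}, $u_0$ is a Lipschitz function depending on $h$, constant outside $[0,1]$, with $\|u_0\|_{TV}\le1$.
\end{theorem}

\begin{remark}
Unlike \cite{MV}, these results are restricted to one dimension and uniform meshes. We do not treat other limiters or nonconvex fluxes, nor large upward jumps for the upwind schemes (a), (b) in case (C).
\end{remark}

\subsection{Sketch of the proof of Theorem~\ref{main}}

Take $h=\delta t=1$ and $V=\|u_0\|_{TV}$. In case (L), one step of the scheme makes an error of size $|\Delta v_j|$ on the primitive of the solution. After interpolation with the total variation, \eqref{estL} follows from the smoothing estimate
\begin{equation}\label{smooth}
\sum_{n<N}\sum_j|\Delta v^n_j|\le CN^{2/3}V.
\end{equation}
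The bound on the total variation alone gives $CNV$, which corresponds to the order $1/2$.

The scheme dissipates the $\ell^2$-norm of $v$, but only through the second differences of $v$, and this is too weak for \eqref{smooth}. The key observation is that the scheme acts \emph{additively on the horizontal layers of $v^\pm$}. Hence the $\ell^2$-inequality can be applied to the truncation $\min(v^\pm,k)$. This sequence has a corner wherever $v^\pm$ crosses the level $k$, and a corner dissipates the square of the slope. Integrating in $k$, we get
$$
\sum_n\sum_j|\Delta\min((v^n)^\pm,K)_j|^3\le CK^2V .
$$
Since $|v_j^n|>K/2$ for at most $2V/K$ indices $j$, the H\"older inequality gives \eqref{smooth} for each dyadic range of values of $|v|$. A localization at the scale $N^{1/3}$ shows that essentially one range matters at each place.

In case (C), \eqref{smooth} cannot be expected, since a shock contributes to the sum at every step. But the errors made inside a shock are forgotten. If $\tau$ steps remain, the minimizers in \eqref{HL} only see negative increments of size $O(1/(m\tau))$, unless there are comparable positive increments nearby. At these low levels, compression has no time to spoil the cubic estimate. The errors made in a rarefaction are spread over a whole fan; we control them by the dissipation of $\sum_j(v_j^+)^{4/3}$.

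\section{Classical results}\label{s2}

From now on we rescale $x$ and $t$ so that $h=\delta t=1$. The flux becomes $\phi$, and $L^1$-norms are divided by $h$. We set $V=\|u_0\|_{TV}$ and assume $V>0$. When a single step is considered, we drop the superscript $n$.

Freeze the coefficients $\nu_j$, $\beta_j$ of step $n$. For a nonnegative sequence $z$, define
$$
G_j(z)=\nu_jz_j+\beta_jz^\flat_j-\beta_{j-1}z^\flat_{j-1},\qquad (Lz)_j=z_j-G_j(z)+G_{j-1}(z),
$$
that is,
\begin{equation}\label{L}
(Lz)_j=(1-\nu_j)z_j+\nu_{j-1}z_{j-1}-\beta_jz^\flat_j+2\beta_{j-1}z^\flat_{j-1}-\beta_{j-2}z^\flat_{j-2}.
\end{equation}

\begin{lemma}\label{basic}
{\rm(i)} We have $\sum_j(Lz)_j=\sum_jz_j$ and
$$
0\le(Lz)_j\le z_j+z_{j-1},\qquad z_j\le(Lz)_j+(Lz)_{j+1}.
$$
{\rm(ii)} If $\psi_1,\psi_2$ are nonnegative and nondecreasing, then
$$
L(\psi_1(z)+\psi_2(z))=L\psi_1(z)+L\psi_2(z).
$$
{\rm(iii)} We have $v^{n+1}=Lv^+-Lv^-$, hence $(v^{n+1})^\pm\le Lv^\pm$. The value $u^{n+1}_j$ lies between $u^n_{j-1}$ and $u^n_j$, and $\sum_j|v^n_j|\le V$ for all $n$.
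\end{lemma}

{\bf Proof of Lemma~\ref{basic}:} The numbers $z_j^\flat$, $z^\flat_{j-1}$ lie in $[0,z_j]$, and $\beta_{j-1}\le\nu_j\le1-\beta_j$ by \eqref{beta}. So $0\le G_j(z)\le z_j$, which gives (i). Point (ii) holds because $\psi(z)^\flat=\psi(z^\flat)$ for a nondecreasing $\psi$. Finally $s_j=(v^+)^\flat_j-(v^-)^\flat_j$, so $F_j-F_{j-1}=G_j(v^+)-G_j(v^-)$. This gives (iii), since $\sum_j|v_j^0|\le V$. \qed
\medskip

Let $w^n$ be the continuous piecewise affine function such that $w^n(j)=u^n_j$. Its derivative on $(j-1,j)$ is $v^n_j$. By Lemma~\ref{basic}, $\|w^n\|_{TV}\le V$ and
\begin{equation}\label{interp}
\|w^n-u_h(\cdot,n)\|_{L^1}+\|w^0-u_0\|_{L^1}+\|w^1-w^0\|_{L^1}\le CV .
\end{equation}
We shall also use the inequality
\begin{equation}\label{GN}
\|W'\|_{L^1}\le C\,\|W\|_{L^1}^{1/2}\,\|W'\|_{TV}^{1/2}.
\end{equation}
Indeed, comparing $W'$ with $(W(\cdot+\varepsilon)-W)/\varepsilon$ gives $\|W'\|_{L^1}\le\varepsilon\|W'\|_{TV}+2\|W\|_{L^1}/\varepsilon$ for every $\varepsilon>0$.

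\section{Weak Formulation}\label{s3}

Let $\mathcal F^n$ be the continuous piecewise affine function with $\mathcal F^n(j)=F^n_j$. We choose a primitive $U^0$ of $w^0$ and set
$$
U^{n+1}(x)=U^n(x)-\int_{x-1}^x\mathcal F^n(y)\,dy,\qquad \delta^n=U^{n+1}-S_1U^n .
$$
By \eqref{scheme}, $(U^n)'=w^n$ for all $n$. The function $\delta^n$ is the consistency error of step $n$, and for $N<N'$,
\begin{equation}\label{tele}
U^{N'}-S_{N'-N}U^N=\sum_{n=N}^{N'-1}\big(S_\tau U^{n+1}-S_{\tau+1}U^n\big),\qquad \tau=N'-n-1 .
\end{equation}

\begin{lemma}\label{defect}
For $x\in(i-1,i+1]$ we have $|\delta^n(x)|\le C\mathcal E_i$, where
$$
\mathcal E_i=\osc_iv+M\hat v_i^{\,2}.
$$
\end{lemma}

{\bf Proof of Lemma~\ref{defect}:} Let $\bar w=w(x)$, $\nu=\phi'(\bar w)$ and $p=v_i$. The integral which defines $U^{n+1}(x)$ involves the $F_j$ with $i-2\le j\le i+1$. For these indices,
$$
u_j=\bar w+p\,(j-x)+O(\osc_iv),\quad s_j=p+O(\osc_iv),\quad \beta_j=B(\nu)+O(M\hat v_i).
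$$
Hence $F_j=\phi(\bar w)+\nu p\,(j-x)+B(\nu)p+O(\mathcal E_i)$, and
$$
\int_{x-1}^x\mathcal F=\phi(\bar w)-\tfrac12\nu^2p+O(\mathcal E_i).
$$
Since $U^n(x-\nu)=U^n(x)-\nu\bar w+\frac12\nu^2p+O(\mathcal E_i)$, we get
\begin{equation}\label{onestep}
U^{n+1}(x)=U^n(x-\nu)+\nu\bar w-\phi(\bar w)+O(\mathcal E_i).
\end{equation}
This is the claim in case (L).

In case (C), the main term in \eqref{onestep} is the value at $y=x-\nu$ of $g(y)=U^n(y)+\phi^*(x-y)$, and $S_1U^n(x)=\min g$. A minimizer $y_*$ satisfies $x-y_*=\phi'(w(y_*))\in(0,1)$. So $|w(y_*)-\bar w|\le C\hat v_i$ and $|y_*-(x-\nu)|\le CM\hat v_i$. For $y$ between $y_*$ and $x-\nu$, both $w(y)$ and $(\phi^*)'(x-y)$ are within $C\hat v_i$ of $\bar w$, so that $|g'(y)|\le C\hat v_i$. Therefore $0\le g(x-\nu)-\min g\le CM\hat v_i^2$. \qed
\medskip

In case (C), only a part of the consistency error is transmitted to later times. We set
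$$
P_i=\max_{|j-i|\le7}v_j^+ .
$$

\begin{lemma}\label{contact}
In case {\rm(C)}, there is a constant $C_1$ such that, for $\tau\ge1$,
$$
\|S_\tau U^{n+1}-S_{\tau+1}U^n\|_{L^1}\le C\sum_{i\in\mathcal C}(1+m\tau P_i)\,\mathcal E_i,
$$
where $\mathcal C=\big\{i\,:\,\hat v_i\le C_1\big(P_i+1/(m\tau)\big)\big\}$.
\end{lemma}

{\bf Proof of Lemma~\ref{contact}:} We start with two properties of the smallest minimizer $y$ in the formula for $S_\tau U^n(x)$, valid for all $n$ and $\tau$. First, $x=y+\tau\phi'(w^n(y))$ and $y$ is nondecreasing in $x$. Hence
\begin{equation}\label{length}
\big|\{x\,:\,y\in(i-1,i]\}\big|\le1+\tau M(v^n_i)^+ .
\end{equation}
Second, $(\phi^*)''\le1/m$, so minimality gives
$$
\int_\R(6-|\xi-y|)^+\,(w^n)'(\xi)\,d\xi=U^n(y+6)-2U^n(y)+U^n(y-6)\ge-\frac{36}{m\tau}.
$$
If $y\in(i-1,i]$, this implies
\begin{equation}\label{noshock}
\sum_{|j-i|\le4}(v^n_j)^-\le\frac{36}{m\tau}+6\sum_{|j-i|\le6}(v^n_j)^+ .
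\end{equation}

Now let $y_0$ and $y_1$ be the smallest minimizers for $S_{\tau+1}U^n(x)$ and $S_\tau U^{n+1}(x)$. The point $y_0'=y_0+\phi'(w^n(y_0))$ is a minimizer for $S_\tau(S_1U^n)(x)$, and $0<y_0'-y_0<1$. Testing each minimum with the minimizer of the other one, we find
\begin{equation}\label{sandwich}
\delta^n(y_1)\le S_\tau U^{n+1}(x)-S_{\tau+1}U^n(x)\le\delta^n(y_0').
\end{equation}
If $y_0\in(i-1,i]$, then $i\in\mathcal C$ by \eqref{noshock}. If $y_1\in(i-1,i]$, then \eqref{noshock} holds for $v^{n+1}$. By Lemma~\ref{basic}, we have $(v^{n+1}_j)^+\le(Lv^+)_j\le2P_i$ for $|j-i|\le6$, and
$$
v_j^-\le(Lv^-)_j+(Lv^-)_{j+1},\qquad Lv^-\le Lv^++(v^{n+1})^- .
$$
So again $i\in\mathcal C$. In both cases, by \eqref{length}, the corresponding points $x$ form a set of measure at most $C(1+m\tau P_i)$. We conclude by integrating \eqref{sandwich} and using Lemma~\ref{defect}. \qed

\section{Energy Estimates}\label{s4}

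For $k>0$ and $z\ge0$, we introduce the truncated energy
$$
H_k(z)=\min(z,k)^2+2k(z-k)^+ .
$$
It is nondecreasing and $2k$-Lipschitz, and $H_k(z)\le z^2$. For a nonnegative sequence $\zeta$ we set
$$
\Gamma(\zeta)=L(\zeta^2)-(L\zeta)^2 .
$$
The first lemma is the main idea of the paper: the evolution of $H_k(z)$ is governed by the quadratic energy of the truncated sequence.

\begin{lemma}\label{huber}
Let $z\ge0$ and $\zeta=\min(z,k)$. Then, term by term,
$$
H_k(Lz)\le L(H_k(z))-\Gamma(\zeta).
$$
\end{lemma}

{\bf Proof of Lemma~\ref{huber}:} Let $\rho=(z-k)^+$. By Lemma~\ref{basic}, $Lz=L\zeta+L\rho$, and both terms are nonnegative. So $H_k(Lz)\le(L\zeta)^2+2kL\rho$. By the same lemma, $L(H_k(z))=L(\zeta^2)+2kL\rho$. \qed
\medskip

We next compute $\Gamma$ for constant coefficients. This is a local form of the $\ell^2$-stability of \cite{KPT}. We write
$$
a_j=(\Delta\zeta_j)^+,\qquad b_j=(\Delta\zeta_j)^-,\qquad A_j=a_j-a_{j-1},\qquad A'_j=b_j-b_{j+1}.
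$$

\begin{lemma}\label{carre}
Assume that $\nu_j\equiv\nu\in[\theta,1-\theta]$ and $\beta_j\equiv\beta=B(\nu)$. Then
$$
\Gamma(\zeta)_j\ge\gamma\,(A_j^2+A_j'^2)+Q_j(\nu)-Q_{j-1}(\nu),
$$
where $\gamma=\theta^3/4$ and $Q_j(\nu)=B(\nu)\big[(2-\nu)a_j^2-(1+\nu)b_{j+1}^2\big]$.
\end{lemma}

{\bf Proof of Lemma~\ref{carre}:} By \eqref{L}, $\Gamma(\zeta)_j$ is the variance of the signed measure of total mass $1$ which gives the weights $1-\nu$, $\nu$, $-\beta$, $2\beta$, $-\beta$ to the points $\zeta_j$, $\zeta_{j-1}$, $\zeta_j^\flat$, $\zeta^\flat_{j-1}$, $\zeta^\flat_{j-2}$. We subtract $\zeta^\flat_{j-1}$ from these points, which become
$$
a_j,\qquad b_j,\qquad a_j-b_{j+1},\qquad 0,\qquad b_j-a_{j-1}.
$$
The mean is then $(1-\nu)a_j+\nu b_j-\beta(A_j+A'_j)$. Using $a_jb_j=0$ and $\nu(1-\nu)=2\beta$, we obtain
\begin{align*}
\beta^{-1}\Gamma(\zeta)_j={}&2a_j^2+2b_j^2-(a_j-b_{j+1})^2-(b_j-a_{j-1})^2\\
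&+2\big((1-\nu)a_j+\nu b_j\big)(A_j+A'_j)-\beta(A_j+A_j')^2 .
\end{align*}
Now $2a_jA_j=A_j^2+a_j^2-a_{j-1}^2$ and $2b_jA'_j=A_j'^2+b_j^2-b_{j+1}^2$, while $a_jA'_j=-a_jb_{j+1}$ and $b_jA_j=-a_{j-1}b_j$. Hence
\begin{align*}
\beta^{-1}\Gamma(\zeta)_j={}&(1-\nu)A_j^2+\nu A_j'^2-\beta(A_j+A'_j)^2+2\nu a_jb_{j+1}+2(1-\nu)a_{j-1}b_j\\
&+(2-\nu)(a_j^2-a_{j-1}^2)+(1+\nu)(b_j^2-b_{j+1}^2).
\end{align*}
Since $(A_j+A_j')^2\le2A_j^2+2A_j'^2$, the first line is at least $(1-\nu)^2A_j^2+\nu^2A_j'^2$. Finally $\beta\ge\theta/4$. \qed
\medskip

The dissipation detects the corners created by the truncation. Let $\zeta=\min(z,k)$, and set
$$
e_j(k)=\begin{cases}\big(k-\min(z_{j-1},z_j)\big)^2&\mbox{if $k$ lies strictly between $z_{j-1}$ and $z_j$,}\\ 0&\mbox{otherwise.}\end{cases}
$$
If $z_{j-1}<k<z_j$, then $a_j=k-z_{j-1}$ and $a_{j+1}=0$. If $z_j<k<z_{j-1}$, then $b_j=k-z_j$ and $b_{j-1}=0$. Therefore
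\begin{equation}\label{corner}
A_{j+1}^2+A_{j-1}'^2\ge e_j(k),\qquad \int_0^Ke_j(k)\,dk=\tfrac13\,|\Delta\min(z,K)_j|^3 .
\end{equation}

We turn to variable coefficients. We call \emph{block} a maximal interval of indices on which $v_j>0$, or on which $v_j<0$.

\begin{lemma}\label{variable}
Let $\mathcal B$ be a block, $z=|v|\mathbf 1_{\mathcal B}$, $\zeta=\min(z,k)$ and $\omega_j=\min(1,M\hat z_j)$. Then
\begin{align*}
\sum_j\big[H_k(z_j)-H_k((Lz)_j)\big]\ge{}&\gamma\sum_je_j(k)+\sum_j\pi_j\zeta_j^2\\
&-C\sum_j\big(\omega_j\hat\zeta_j\osc_j\zeta+\omega_j^2\hat\zeta_j^{\,2}\big),
\end{align*}
where $|\pi_j|\le M(z_j+z_{j-1})$, and $\pi_j\ge mz_j/2$ if $v>0$ on $\mathcal B$.
\end{lemma}

{\bf Proof of Lemma~\ref{variable}:} By Lemma~\ref{huber} and Lemma~\ref{basic}(i), the left hand side is at least $\sum_j\Gamma(\zeta)_j$.

On sequences supported in $\mathcal B$, the operator $L$ only involves the $\nu_j$ with $j\in\mathcal B$ and the $\beta_j$ with $j,j+1\in\mathcal B$. We may thus redefine the other coefficients. For $\nu_j$ we take the Courant numbers of the monotone sequence obtained by extending $u$ by constants on both sides of the block. For the remaining $\beta_j$ we take $B(\nu_j)$. Then $\pi_j:=\nu_j-\nu_{j-1}$ has the stated properties, and
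$$
|\nu_i-\nu_j|+|\beta_i-B(\nu_j)|\le C\omega_j\qquad\mbox{for }|i-j|\le2 .
$$

Let $L^j$ be the operator with constant coefficients $\nu_j$, $B(\nu_j)$, and $\Gamma^j$ the corresponding $\Gamma$. By \eqref{L}, for every $y\ge0$,
$$
(Ly)_j=(L^jy)_j-\varrho_jy_j+O(\omega_j\osc_jy),\qquad \varrho_j=\pi_j+\Delta\beta_j-\Delta\beta_{j-1}=O(\omega_j).
$$
We apply this to $y=\zeta$ and $y=\zeta^2$. As $(L^j\zeta)_j=\zeta_j+O(\osc_j\zeta)$, we get
$$
\Gamma(\zeta)_j=\Gamma^j(\zeta)_j+\varrho_j\zeta_j^2+O\big(\omega_j\hat\zeta_j\osc_j\zeta+\omega_j^2\hat\zeta_j^{\,2}\big).
$$
By Lemma~\ref{carre} and \eqref{corner},
$$
\sum_j\Gamma^j(\zeta)_j\ge\gamma\sum_je_j(k)+\sum_j\big[Q_j(\nu_j)-Q_j(\nu_{j+1})\big].
$$
Moreover $\sum_j\varrho_j\zeta_j^2=\sum_j\pi_j\zeta_j^2-\sum_j\Delta\beta_j\,(\zeta_{j+1}^2-\zeta_j^2)$. In each of these two formulas, the terms of the last sum are $O(\omega_j\hat\zeta_j\osc_j\zeta)$. \qed
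\medskip

Two blocks of the same sign are separated by at least one index. The corresponding sequences $Lz$ thus have disjoint supports, and their sum is $Lv^\pm$. Likewise, each pair $(j-1,j)$ meets at most one of these blocks. Since $(v^{n+1})^\pm\le Lv^\pm$, we can add the inequalities of Lemma~\ref{variable} over the blocks of a given sign. We do so in two ways.

\begin{proposition}\label{cubic}
For every $K>0$, if $n$ runs over at most $\tau$ consecutive steps, then
$$
\sum_n\sum_j|\Delta\min((v^n)^\pm,K)_j|^3\le CK^2V(1+MK\tau).
$$
\end{proposition}

{\bf Proof of Proposition~\ref{cubic}:} Since $\zeta\le k$ and $\omega_j\le1$, the last two sums in Lemma~\ref{variable} are $O(Mk^2\sum_jz_j)$. We sum over the blocks and over $n$, and use $\sum_jH_k(v^\pm_j)\le2kV$. This gives
$$
\gamma\sum_n\sum_je_j(k)\le2kV+CMk^2V\tau .
$$
It remains to integrate over $k\in(0,K)$ and to use \eqref{corner}. \qed
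\medskip

For $z\ge0$, define
$$
\mathcal I(z)=\sum_j\frac{|\Delta z_j|^3}{\max(z_{j-1},z_j)^{5/3}},
$$
with the convention $0/0=0$. The oscillation on a window is bounded by the sum of the $|\Delta z_i|$ in this window. Hence
\begin{equation}\label{window}
\sum_j(\osc_jz)^3\,\hat z_j^{-5/3}\le C\,\mathcal I(z),
\end{equation}
and the same holds for windows of radius $7$ instead of $3$.

\begin{proposition}\label{positive}
In case {\rm(C)}, if \eqref{small} holds with $\kappa$ small enough, then for $N\ge1$,
$$
\sum_{n\ge N}\Big(\mathcal I((v^n)^+)+m\sum_j((v^n_j)^+)^{7/3}\Big)\le CV(mN)^{-1/3}.
$$
\end{proposition}

{\bf Proof of Proposition~\ref{positive}:} We integrate Lemma~\ref{variable}, for a positive block, against $k^{-5/3}dk$ on $(0,\infty)$. The integrals of $H_k(z)$, $\min(z,k)^2$ and $\min(z,k)$ are positive constant multiples of $z^{4/3}$, $z^{4/3}$ and $z^{1/3}$. The integral of $\sum_je_j(k)$ is at least $\mathcal I(z)/3$. As $\osc_j\zeta\le\osc_jz$, we obtain
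$$
\sum_j\big[z_j^{4/3}-(Lz)_j^{4/3}\big]\ge c\,\mathcal D-C\sum_j\big(M\hat z_j^{4/3}\osc_jz+M^2\hat z_j^{10/3}\big),
$$
where $\mathcal D=\mathcal I(z)+m\sum_jz_j^{7/3}$. Let $\bar z=\max_jz_j$. By the H\"older inequality and \eqref{window},
$$
M\sum_j\hat z_j^{4/3}\osc_jz\le C\big(M\bar z\,\mathcal I(z)\big)^{1/3}\Big(M\sum_jz_j^{7/3}\Big)^{2/3}\le C(M\bar z)^{1/3}\mathcal D .
$$
Also $M^2\sum_j\hat z_j^{10/3}\le CM\bar z\,\mathcal D$. So both error terms are absorbed if $M\bar z\le\kappa$ and $\kappa$ is small enough.

Let $Y_n=\sum_j((v^n_j)^+)^{4/3}$. Summing over the positive blocks, we have proved that
\begin{equation}\label{Y}
Y_n-Y_{n+1}\ge c\Big(\mathcal I((v^n)^+)+m\sum_j((v^n_j)^+)^{7/3}\Big)
\end{equation}
provided $M\max_j(v^n_j)^+\le\kappa$. This maximum is at most $\sup u_0-\inf u_0$, and at most $Y_n^{3/4}$. By \eqref{small} and induction, \eqref{Y} holds for all $n$.

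By the H\"older inequality, $Y_n^4\le V^3\sum_j((v_j^n)^+)^{7/3}$. Thus $Y_n-Y_{n+1}\ge cmV^{-3}Y_n^4$. As long as $Y_{n+1}>0$, this gives $Y_{n+1}^{-3}-Y_n^{-3}\ge3cmV^{-3}$. Hence $Y_N\le CV(mN)^{-1/3}$, and we conclude by summing \eqref{Y} over $n\ge N$. \qed

\section{Proof of the first part of Theorem~\ref{main}}\label{s5}

We are in case (L), with $\nu=\phi'$ and $\beta=B(\nu)$. We first prove \eqref{smooth}. Let $z^n$ denote either $(v^n)^+$ or $(v^n)^-$, so that $z^{n+1}\le Lz^n$. We have to bound the finite quantity
$$
X=\sum_{n<N}\sum_j|\Delta z^n_j| .
$$
Let $\varepsilon\ge N^{1/3}$, to be chosen later; the constants below do not depend on it. Let $\chi(x)=1/\cosh(x/\varepsilon)$, so that $|\chi^{(r)}|\le C\varepsilon^{-r}\chi$ for $r\le3$. We fix $l\in\Z$ and set
$$
\xi^n_j=j-\nu n-l\varepsilon,\qquad\chi^n_j=\chi(\xi_j^n),
$$
$$
\mathcal M^n=\sum_j\chi^n_jz^n_j,\qquad D^n=\sum_j\chi^n_j|\Delta z^n_j|,\qquad \mu_l=\mathcal M^0+\varepsilon^{-2}\sum_{n<N}D^n .
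$$

\begin{lemma}\label{local}
We have $\mathcal M^n\le C\mu_l$ for $n\le N$, and for every $K>0$,
$$
\sum_{n<N}\sum_j\chi^n_j\,|\Delta\min(z^n,K)_j|^3\le CK^2\mu_l .
$$
\end{lemma}

{\bf Proof of Lemma~\ref{local}:} For $y\ge0$, a summation by parts gives
$$
\sum_j\chi_j^{n+1}(Ly)_j=\sum_jy_j\big((1-\nu)\chi^{n+1}_j+\nu\chi^{n+1}_{j+1}\big)-\beta\sum_jy^\flat_j\big(\chi^{n+1}_j-2\chi^{n+1}_{j+1}+\chi^{n+1}_{j+2}\big).
$$
Up to errors $O(\varepsilon^{-3}\chi^n_j)$, the two parentheses are equal to $\chi^n_j+\beta\chi''(\xi^n_j)$ and $\chi''(\xi^n_j)$. Since $0\le y_j-y_j^\flat\le|\Delta y_{j+1}|$, we get
\begin{equation}\label{transport}
\sum_j\chi^{n+1}_j(Ly)_j\le\sum_j\chi^n_jy_j+C\sum_j\chi^n_j\big(\varepsilon^{-3}y_j+\varepsilon^{-2}|\Delta y_j|\big).
\end{equation}
With $y=z^n$, the Gronwall Lemma and $N\le\varepsilon^3$ give $\mathcal M^n\le C\mu_l$.

Let $k\le K$, $\zeta=\min(z^n,k)$ and $p^n_j=|\Delta\min(z^n,K)_j|$. Then $|\Delta\zeta_j|\le p_j^n\le|\Delta z_j^n|$. By Lemma~\ref{carre}, \eqref{corner} and a summation by parts,
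$$
\sum_j\chi^{n+1}_j\Gamma(\zeta)_j\ge c\sum_j\chi^n_je_j(k)-C\varepsilon^{-1}\sum_j\chi^n_j(p^n_j)^2 .
$$
We multiply the inequality of Lemma~\ref{huber} by $\chi^{n+1}_j$, and use \eqref{transport} with $y=H_k(z^n)$, for which $y_j\le2kz^n_j$ and $|\Delta y_j|\le2k|\Delta z^n_j|$. Summing over $n<N$, we obtain
$$
\sum_{n<N}\sum_j\chi^n_je_j(k)\le Ck\mu_l+C\varepsilon^{-1}\sum_{n<N}\sum_j\chi^n_j(p^n_j)^2 .
$$
After integration over $k\in(0,K)$, this becomes
$$
\sum_{n<N}\sum_j\chi^n_j(p_j^n)^3\le CK^2\mu_l+CK\varepsilon^{-1}\sum_{n<N}\sum_j\chi^n_j(p^n_j)^2 .
$$
We conclude with the Young inequality $CK\varepsilon^{-1}p^2\le\frac12p^3+\frac12C^2K^2\varepsilon^{-2}p$. \qed
\medskip

Let $X_l$ be the part of $X$ which comes from the pairs $(n,j)$ with $|\xi^n_j|\le\varepsilon$; we may assume $\mu_l>0$. For such a pair, $j-1$ and $j$ belong to $J^n=\{i:|\xi^n_i|\le2\varepsilon\}$. On $J^n$ we have $\chi^n\ge c$. The maximum of $z^n$ on $J^n$ is at most its mean plus its variation, so
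\begin{equation}\label{sup}
\max_{J^n}z^n\le C_2(\mu_l/\varepsilon+D^n).
\end{equation}
Set $K_0=2C_2\mu_l/\varepsilon$. We sort the pairs according to $Z=\max(z^n_{j-1},z^n_j)$. When $Z\le K$, we have $\Delta z^n_j=\Delta\min(z^n,K)_j$.

There are at most $CN\varepsilon$ pairs with $Z\le K_0$. By the H\"older inequality and Lemma~\ref{local}, their contribution is at most
$$
C(K_0^2\mu_l)^{1/3}(N\varepsilon)^{2/3}\le C\mu_lN^{2/3}\le C\mu_lN^{1/3}\varepsilon .
$$

Consider next the pairs with $K<Z\le2K$, where $K=2^rK_0$ and $r\ge0$. By \eqref{sup}, they only occur at steps where $D^n\ge K/(2C_2)$. Since $\sum_{n<N}D^n\le\varepsilon^2\mu_l$, the number of such steps is at most
$$
\min(N,C\varepsilon^32^{-r})\le C(N\varepsilon^32^{-r})^{1/2}.
$$
At each step there are at most $C\mathcal M^n/K\le C\mu_l/K$ such pairs. Their contribution is thus at most
$$
C(K^2\mu_l)^{1/3}(\mu_l/K)^{2/3}(N\varepsilon^32^{-r})^{1/3}=C\mu_lN^{1/3}\varepsilon\,2^{-r/3}.
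$$

Summing over $r$, we get $X_l\le CN^{1/3}\varepsilon\mu_l$. Since $\sum_l\chi(x-l\varepsilon)\le C$, a summation over $l$ gives
$$
X\le C_3N^{1/3}\varepsilon\,(V+\varepsilon^{-2}X).
$$
We choose $\varepsilon=\max(1,2C_3)N^{1/3}$ and obtain $X\le CN^{2/3}V$. This proves \eqref{smooth}.

In case (L), the operators $S_\tau$ preserve $L^1$-distances. By \eqref{tele}, Lemma~\ref{defect} and \eqref{smooth},
$$
\|U^N-S_NU^0\|_{L^1}\le C\sum_{n<N}\sum_j|\Delta v^n_j|\le CN^{2/3}V .
$$
The derivative of this function is $w^N-\mathcal S_Nw^0$, whose total variation is at most $2V$. So \eqref{GN} and \eqref{interp} give $\|u_h(\cdot,N)-u(\cdot,N)\|_{L^1}\le CN^{1/3}V$. In the original variables, this is \eqref{estL}. \qed

\section{Proof of the second part of Theorem~\ref{main}}\label{s6}

We are in case (C). In this section, the total number of steps is denoted by $N_0$. By Lemma~\ref{basic}, at each step $n\le N_0$ the number of nonzero increments is at most $\Lambda=\ell/h+4N_0$, where $\ell$ and $h$ are the original lengths. Notice also that $m|v_j|\le|\phi'(u_j)-\phi'(u_{j-1})|\le1$, so that $M|v_j|\le C$.

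\begin{lemma}\label{dyadic}
If $1\le N<N'\le\min(2N,N_0)$, then
$$
\|U^{N'}-S_{N'-N}U^N\|_{L^1}\le CN^{2/3}V\Big(1+\log^+\frac{\Lambda}{mNV}\Big).
$$
\end{lemma}

{\bf Proof of Lemma~\ref{dyadic}:} We use \eqref{tele}. The term with $\tau=0$ is bounded by $CV$, by Lemma~\ref{defect}. For the other ones, $1\le\tau<N$ and we apply Lemma~\ref{contact}. We split the pairs $(n,i)$ with $i\in\mathcal C$ into two families.
\medskip

{\it 1. The pairs with $P_i>1/(m\tau)$.} Here $1+m\tau P_i\le2mNP_i$ and $\hat v_i\le2C_1P_i$. Let $O_i$ be the oscillation of $v^+$ on $\{|j-i|\le7\}$. We claim that $\osc_iv\le CO_i$. This is clear if $v\ge0$ on $\{|j-i|\le3\}$. Otherwise $v^+$ vanishes in this window, so that $O_i=P_i$, while $\osc_iv\le2\hat v_i\le CP_i$. The contribution of this family is therefore at most
$$
CmN\sum_{n\ge N}\sum_i\big(P_iO_i+MP_i^3\big).
$$
By the Young inequality and $MP_i\le C$,
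$$
P_iO_i+MP_i^3\le Cm^{-2/3}\big(O_i^3P_i^{-5/3}+mP_i^{7/3}\big).
$$
By \eqref{window} and Proposition~\ref{positive}, the contribution is at most
$$
Cm^{1/3}N\cdot V(mN)^{-1/3}=CN^{2/3}V .
$$

{\it 2. The pairs with $P_i\le1/(m\tau)$.} Here $1+m\tau P_i\le2$ and $\hat v_i\le2C_1/(m\tau)$. Thus $M\hat v_i^2\le C\hat v_i/\tau$, and these terms contribute at most $CV\log(2N)\le CN^{2/3}V$.

It remains to estimate the terms $\osc_iv$. Their sum is bounded by $C\sum|\Delta z^n_j|$, where $z^n$ is $(v^n)^+$ or $(v^n)^-$, and where the sum runs over both signs and over the pairs $(n,j)$ such that
$$
0<Z:=\max(z^n_{j-1},z^n_j)\le\frac{2C_1}{m\tau}.
$$
For $K\in2^{\Z}$, consider those pairs for which $K/2<Z\le K$. They satisfy $\Delta z^n_j=\Delta\min(z^n,K)_j$, and they only occur in the steps where
$$
1\le\tau\le\tau_K:=\min\Big(N,\frac{4C_1}{mK}\Big).
$$
At each step there are at most $C\min(\Lambda,V/K)$ of them. Since $MK\tau_K\le C$, Proposition~\ref{cubic} and the H\"older inequality bound their contribution by
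$$
C(K^2V)^{1/3}\big(\tau_K\min(\Lambda,V/K)\big)^{2/3}\le CN^{2/3}V\min\Big(1,\frac1{mNK}\Big)^{2/3}\min\Big(1,\frac{K\Lambda}V\Big)^{2/3}.
$$
The product of the two minima is at most $1$. It decays geometrically for $K\ge1/(mN)$ and for $K\le V/\Lambda$. Summing over $K\in2^\Z$ gives the Lemma. \qed
\medskip

By \eqref{GN}, under the assumptions of Lemma~\ref{dyadic},
$$
\|w^{N'}-\mathcal S_{N'-N}w^N\|_{L^1}\le CN^{1/3}V\Big(1+\log^+\frac\Lambda{mNV}\Big)^{1/2}.
$$
Set $N_r=\lceil2^{-r}N_0\rceil$. As long as $N_r\ge2$, we have $N_{r+1}<N_r\le2N_{r+1}$ and $2^{-r-1}N_0\le N_{r+1}\le2^{-r}N_0$. We apply the last estimate with $(N,N')=(N_{r+1},N_r)$. We add the results by means of the $L^1$-contraction property, and treat the first step by \eqref{interp} and Theorem~\ref{exact}. This gives
\begin{align*}
\|u_h(\cdot,N_0)-u(\cdot,N_0)\|_{L^1}&\le CV+CV\sum_{r\ge0}(2^{-r}N_0)^{1/3}\Big(1+r+\log^+\frac\Lambda{mN_0V}\Big)^{1/2}\\
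&\le CN_0^{1/3}V\Big(1+\log^+\frac\Lambda{mN_0V}\Big)^{1/2}.
\end{align*}
In the original variables, $mN_0=h^{-1}t\min_If''$ and $\Lambda=h^{-1}(\ell+4t/\lambda)$. We have proved \eqref{estC}. \qed

\section{Proof of Theorem~\ref{opt}}\label{s7}

The lower bounds come from the energy of $u_h$ itself, which the scheme dissipates in every block.

\begin{lemma}\label{loss}
Let $\bar u\in I$ and $y^n=u^n-\bar u$. Assume that $y^n\in\ell^2$, $|y^n_j|\le\sigma$ and $M\sigma\le1$. Then
$$
\|y^n\|_{\ell^2}^2-\|y^{n+1}\|_{\ell^2}^2\ge c\sum_{\mathcal B}\max_{j\in\mathcal B}v_j^2-CM^2\sigma^3V,
$$
where the sum runs over the blocks of $v=v^n$.
\end{lemma}

{\bf Proof of Lemma~\ref{loss}:} Let $\nu=\phi'(\bar u)$, $\beta=B(\nu)$, and let $\tilde y_j=y_j-\nu v_j-\beta\Delta s_j$ be the result of one step with constant coefficients. Set $p_j=v_j(v_j-s_{j-1})$ and $p_j'=v_j(v_j-s_j)$. These numbers are nonnegative, and $(\Delta s_j)^2\le p_j+p_j'$. A summation by parts gives
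$$
\|y\|^2-\|\tilde y\|^2=2\beta\sum_j\big((1-\nu)p_j+\nu p_j'\big)-\beta^2\sum_j(\Delta s_j)^2\ge\beta(1-\nu)\sum_jp_j .
$$
On a block, with $z=|v|\mathbf 1_{\mathcal B}$, we have $p_j=z_j(\Delta z_j)^+\ge\frac12(z_j^2-z_{j-1}^2)^+$. So $\sum_{j\in\mathcal B}p_j\ge\frac12\max_{\mathcal B}v_j^2$.

Next, $y^{n+1}=\tilde y-\Delta R$, where
$$
R_j=\psi(y_j)+O(M\sigma|s_j|),\qquad \psi(y)=\phi(\bar u+y)-\phi(\bar u)-\nu y .
$$
We have $\Delta R_j=O(M\sigma|v_j|)$ and $\tilde y_j=y_j+O(|v_j|)$. Moreover
$$
R_jv_{j+1}=\int_{y_j}^{y_{j+1}}\psi+O(M\sigma v_{j+1}^2),
$$
so that $\sum_jy_j\Delta R_j=-\sum_jR_jv_{j+1}=O(M\sigma\|v\|^2)$. Hence
$$
\|y^{n+1}\|^2\le\|\tilde y\|^2+CM\sigma\|v\|^2 .
$$
Finally, let $V_{\mathcal B}=\sum_{j\in\mathcal B}|v_j|\le2\sigma$. Then $\|v\|^2\le\sum_{\mathcal B}V_{\mathcal B}\max_{\mathcal B}|v_j|$. We conclude by the Young inequality, since $\sum_{\mathcal B}V_{\mathcal B}^2\le2\sigma V$. \qed
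\medskip

We denote by $E$ the largest $L^1$-error over the steps $n\le N$, in the rescaled variables. We must show that $E$ is bounded below by a multiple of $N^{1/3}$.
\medskip

{\it Case {\rm(L)}.} The exact solution is the characteristic function of an interval of length $1/h=\lambda N/t$. We may assume $E\le N^{1/3}$, which is much smaller than $1/h$. At each step, within distance $4E+3$ of the left jump, there is a cell where $u_j\le1/4$ and a cell where $u_j\ge3/4$. So $\max_j|v_j|\ge c/(E+1)$, and Lemma~\ref{loss} with $\bar u=0$ gives
$$
\|u^0\|_{\ell^2}^2-\|u^N\|_{\ell^2}^2\ge\frac{cN}{(E+1)^2}.
$$
As in \cite[Lemma 4.1]{MV}, the left hand side is at most $2E$, because
$$
\|u^0\|_{\ell^2}^2\le\|u_0\|_{L^2}^2=\|u(\cdot,N)\|^2_{L^2}\le\|u^N\|_{\ell^2}^2+2E .
$$
Thus $E(E+1)^2\ge cN$, as required.
\medskip

{\it Case {\rm(C)}.} Fix $\bar u$ in the interior of $I$, and $\nu=\phi'(\bar u)$. For a small $\kappa_1>0$ to be chosen, we set
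$$
\varepsilon=\kappa_1N^{1/3},\qquad \sigma=\frac{\kappa_2\,\varepsilon}N,\qquad q=\Big\lfloor\frac1{h\varepsilon}\Big\rfloor,\qquad \kappa_2=\min\Big(\frac1{100M},\frac t{4\lambda}\Big).
$$
In the rescaled variables, let $u_0(x)=\bar u+\sigma\sin(2\pi x/\varepsilon)$ on $[0,q\varepsilon]$, and $u_0=\bar u$ elsewhere. Then $V=4q\sigma\le1$. Since $NM\|u_0'\|_\infty\le2\pi/100$, the exact solution is given by characteristics up to time $N$, and
$$
|u(x,n)-u_0(x-\nu n)|\le\|u_0'\|_\infty NM\sigma\le\sigma/10 .
$$
Each of the $q$ translated periods thus contains an interval of length $\varepsilon/4$ on which $u-\bar u\ge0.6\,\sigma$, followed by another one on which $u-\bar u\le-0.6\,\sigma$.

Suppose that $E\le q\sigma\varepsilon/80$. Then, at each step and in at least $q/2$ periods, the first interval meets a cell where $y_j>\sigma/2$ and the second one meets a cell where $y_j<-\sigma/2$. Between these two cells, some increment is at most $-\sigma/\varepsilon$. Different periods provide different blocks, since $y$ has to rise between them. Summing Lemma~\ref{loss} over $n<N$, we get
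$$
N\big(c\,q\sigma^2\varepsilon^{-2}-CM^2q\sigma^4\big)\le\|y^0\|^2_{\ell^2}\le q\varepsilon\sigma^2 .
$$
As $M\sigma\varepsilon\to0$ when $N\to\infty$, this implies $N\le C\varepsilon^3=C\kappa_1^3N$ for large $N$, which is false if $\kappa_1$ is small enough. Hence $E>q\sigma\varepsilon/80$. In the original variables, the error is at least $hq\sigma\varepsilon/80\ge\sigma/160$, and $\sigma$ is a fixed multiple of $h^{2/3}$. \qed

\begin{thebibliography}{KPT05}

\bibitem[BAR08]{BAR} J.~W. Banks, T.~Aslam, and W.~J. Rider, \emph{On sub-linear convergence for linearly degenerate waves in capturing schemes}, J. Comput. Phys. \textbf{227} (2008), 6985--7002.

\bibitem[CH00]{CH} C.~Chainais-Hillairet, \emph{Second-order finite-volume schemes for a non-linear hyperbolic equation: error estimate}, Math. Methods Appl. Sci. \textbf{23} (2000), 467--490.

\bibitem[Eva10]{Eva} L.~C. Evans, \emph{Partial differential equations}, 2nd ed., American Mathematical Society, Providence, 2010.

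\bibitem[Har83]{Har} A.~Harten, \emph{High resolution schemes for hyperbolic conservation laws}, J. Comput. Phys. \textbf{49} (1983), 357--393.

\bibitem[KPT05]{KPT} S.~Konyagin, B.~Popov, and O.~Trifonov, \emph{On convergence of minmod-type schemes}, SIAM J. Numer. Anal. \textbf{42} (2005), 1978--1997.

\bibitem[KR18]{KR} D.~Kr\"oner and M.~Rokyta, \emph{Error estimates for higher-order finite volume schemes for convection-diffusion problems}, J. Numer. Math. \textbf{26} (2018), 35--62.

\bibitem[Kru70]{Kru} S.~N. Kru\v{z}kov, \emph{First order quasilinear equations in several independent variables}, Math. USSR Sb. \textbf{10} (1970), 217--243.

\bibitem[Kuz76]{Kuz} N.~N. Kuznetsov, \emph{Accuracy of some approximate methods for computing the weak solutions of a first-order quasi-linear equation}, USSR Comput. Math. Math. Phys. \textbf{16} (1976), 105--119.

\bibitem[LS95]{LS} P.-L. Lions and P.~E. Souganidis, \emph{Convergence of MUSCL and filtered schemes for scalar conservation laws and Hamilton--Jacobi equations}, Numer. Math. \textbf{69} (1995), 441--470.

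\bibitem[LT01]{LT} C.-T. Lin and E.~Tadmor, \emph{$L^1$-stability and error estimates for approximate Hamilton--Jacobi solutions}, Numer. Math. \textbf{87} (2001), 701--735.

\bibitem[MV05]{MV} B.~Merlet and J.~Vovelle, \emph{Error estimate for the Finite Volume scheme applied to the linear advection equation}, arXiv:math/0509274 (2005).

\bibitem[NT90]{NT90} H.~Nessyahu and E.~Tadmor, \emph{Non-oscillatory central differencing for hyperbolic conservation laws}, J. Comput. Phys. \textbf{87} (1990), 408--463.

\bibitem[NT92]{NT92} H.~Nessyahu and E.~Tadmor, \emph{The convergence rate of approximate solutions for nonlinear scalar conservation laws}, SIAM J. Numer. Anal. \textbf{29} (1992), 1505--1519.

\bibitem[NTT94]{NTT} H.~Nessyahu, E.~Tadmor, and T.~Tassa, \emph{The convergence rate of Godunov type schemes}, SIAM J. Numer. Anal. \textbf{31} (1994), 1--16.

\bibitem[PT06a]{PTa} B.~Popov and O.~Trifonov, \emph{Order of convergence of second order schemes based on the minmod limiter}, Math. Comp. \textbf{75} (2006), 1735--1753.

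\bibitem[PT06b]{PTb} B.~Popov and O.~Trifonov, \emph{One-sided stability and convergence of the Nessyahu--Tadmor scheme}, Numer. Math. \textbf{104} (2006), 539--559.

\bibitem[{\c{S}}ab97]{Sab} F.~{\c{S}}abac, \emph{The optimal convergence rate of monotone finite difference methods for hyperbolic conservation laws}, SIAM J. Numer. Anal. \textbf{34} (1997), 2306--2318.

\bibitem[Swe84]{Swe} P.~K. Sweby, \emph{High resolution schemes using flux limiters for hyperbolic conservation laws}, SIAM J. Numer. Anal. \textbf{21} (1984), 995--1011.

\bibitem[TT95]{TT} T.~Tang and Z.~H. Teng, \emph{The sharpness of Kuznetsov's $O(\sqrt{\Delta x})$ $L^1$-error estimate for monotone difference schemes}, Math. Comp. \textbf{64} (1995), 581--589.

\bibitem[vL79]{vL} B.~van Leer, \emph{Towards the ultimate conservative difference scheme. V. A second-order sequel to Godunov's method}, J. Comput. Phys. \textbf{32} (1979), 101--136.

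\end{thebibliography}
\end{document}
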